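\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{claim}[subsection]{Claim}
\newtheorem{corr}[subsection]{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gm}{\mathfrak m}

\DeclareMathOperator{\Hr}{H}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}
\pagestyle{plain}

\title{On the failure of the mod $p$ K\"unneth conjecture for abelian varieties}
\author{Claude}
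\date{Autonomous unpublished manuscript}

\begin{abstract}
At every prime $p$, we show that the K\"unneth standard conjecture with coefficients in $\F_p$ fails for abelian varieties. This settles a question left open by Suh in his work on a problem of Venkatesh. More precisely, on a very general principally polarized abelian variety of dimension $g \geq 2p$, only the first and the last K\"unneth projector are algebraic mod $p$. For larger $g$ we determine all cycle classes mod $p$ on the powers of such a variety. We also show that its reduced integral homological motive is indecomposable for $g \geq 5$. The proofs use operations in $\K$-theory to propagate a divisibility theorem of Engel and Schreieder.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\medskip
\noindent
The standard conjecture of K\"unneth type predicts that the projectors onto the rational cohomology groups of a smooth projective variety are induced by algebraic cycles. For abelian varieties this is a classical theorem of Lieberman \cite{Kl}: multiplication by an integer $r$ acts on $\Hr^i$ by $r^i$, and so the projectors are polynomials in its graph. Deninger and Murre refined this to a canonical decomposition of the rational Chow motive \cite{DM}. All these constructions introduce denominators, and several authors have tried to control them. In dimension $g$, Fourier theory and the resulting decompositions are available once $(2g+1)!$ is inverted \cite{H}. If Chow groups are replaced by \'etale Chow groups, then over $\C$ the projectors exist with no denominators at all \cite{RS,Ka}.

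\medskip
\noindent
Motivated by torsion automorphic forms, Venkatesh asked whether the K\"unneth conjecture could hold with coefficients in $\F_p$. Suh \cite{S} found counterexamples by means of the Bockstein homomorphism. That obstruction needs torsion in integral cohomology, and he left open whether the conjecture can fail for a variety whose cohomology is torsion free. For abelian varieties he bounded the primes at which a failure might occur, and he proved that there is none for Jacobians. In this article we show that the conjecture does fail for abelian varieties, at every prime. In large dimension we prove much more: mod $p$, a very general abelian variety has no self-correspondences beyond those that come from its group law.

\medskip
\noindent
Our geometric input is the failure of the integral Hodge conjecture for the classes $\theta^k/k!$, discovered by Engel, de Gaay Fortman and Schreieder \cite{EGFS} and extended to all primes by Engel and Schreieder \cite{ES}. If these classes are algebraic, then so are the K\"unneth projectors. We need an implication in the other direction, and we find one in $\K$-theory, where the Fourier--Mukai transform \cite{Mu} has no denominators. Given a cycle that represents the first K\"unneth projector, we lift it to $\K$-theory and transform it in one of the two variables. The $p$-th Chern class of the result turns out to be a class that cannot be algebraic. To treat arbitrary cycles, we collect the congruences satisfied by Chern characters in all dimensions into a single homogeneous ideal.

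\medskip
\noindent
Section \ref{back} fixes notation and states the results. The ideal of congruences is constructed in Section \ref{ideal}, and explicit elements of it are produced in Section \ref{cong}. The proofs of the main results occupy Section \ref{proofs}.

\section{Background and Statement of results} \label{back}

\medskip
\noindent
We work over $\C$, with singular cohomology. Given a ring $\Lambda$, a class with coefficients in $\Lambda$ is called {\em algebraic} if it is a $\Lambda$-linear combination of classes of subvarieties. An integral class is {\em algebraic mod $p$} if its reduction to $\F_p$-coefficients is algebraic. The integral cohomology of an abelian variety is an exterior algebra. It is therefore torsion free, and every class $d$ of degree two has integral divided powers $d^{[k]} = d^k/k!$.

\medskip
\noindent
Throughout, $(X,\theta)$ denotes a very general principally polarized abelian variety of dimension $g$, with $\theta \in \Hr^2(X,\Z)$. That is, its moduli point avoids a suitable countable union of proper closed subvarieties. We shall use the following result. Its cases $p=2,3$ are due to Engel, de Gaay Fortman and Schreieder (see \cite{EGFS} and the references in \cite{ES}).

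\begin{thm} \cite[Theorem 1.1]{ES} \label{ES}
Let $1 \leq k < g$. If $m\,\theta^{[k]} \in \Hr^{2k}(X,\Z)$ is algebraic, then $m$ is divisible by every prime $p \leq (k+1)/2$.
\end{thm}

\noindent
A class $\gamma \in \Hr^{2g}(X \times X)$ acts on $\Hr^\ast(X)$ by $\alpha \mapsto \pr_{2\ast}(\pr_1^\ast \alpha \cdot \gamma)$. This identifies $\Hr^{2g}(X \times X)$ with the ring of degree preserving endomorphisms of $\Hr^\ast(X)$. The class of the diagonal decomposes as
\[ \Delta = \pi_0 + \pi_1 + \cdots + \pi_{2g}, \quad \quad \pi_i \in \Hr^{2g-i}(X,\Z) \otimes \Hr^i(X,\Z), \]
where $\pi_i$ is the K\"unneth projector onto $\Hr^i(X)$. The extreme projectors $\pi_0 = [0 \times X]$ and $\pi_{2g} = [X \times 0]$ are algebraic. Our main theorem concerns the others:

\begin{thm} \label{T1}
Let $p$ be a prime, and let $X$ be a very general principally polarized abelian variety of dimension $g \geq 2p$. Then none of the projectors $\pi_1, \ldots, \pi_{2g-1}$ is algebraic mod $p$.
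\end{thm}

\noindent
In particular, if $X$ has a Chow--K\"unneth decomposition with coefficients in a subring $\Lambda \subseteq \Q$, then every prime $p \leq g/2$ is invertible in $\Lambda$. So the integral projectors of \cite{RS,Ka} do not lift to ordinary Chow groups once $g \geq 4$.

\begin{remark}
The bound $g \geq 2p$ is sharp for $p=2$ and $p=3$. Indeed, if all the classes $\theta^{[k]}$ are algebraic with coefficients in $\Z_{(p)}$, then so are all the $\pi_i$, by formula \eqref{kunneth} below (compare \cite{S,BG}). The hypothesis holds at every prime for Jacobians, and hence for $g \leq 3$. For $g = 4,5$, the variety $X$ is a Prym variety and contains a curve of class $2\theta^{[g-1]}$ \cite{BL}. The symmetric powers of this curve push forward to $2^j\theta^{[g-j]}$, so the hypothesis holds at odd primes. It also holds trivially for $p \geq g$. We do not know what happens when $p \geq 5$ and $p < g < 2p$.
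\end{remark}

\noindent
Let $[r]$ denote multiplication by $r$ on $X$. At the cost of a larger linear bound on $g$, we can list all algebraic correspondences:

\begin{thm} \label{T2}
Assume that $p = 2$ and $g \geq 6$, or that $p$ is odd and $g \geq 6p-3$. Then the algebraic classes in $\Hr^{2g}(X \times X, \F_p)$ form a vector space of dimension $p+1$, with basis $[0]^\ast, [1]^\ast, \ldots, [p-1]^\ast$ and $\pi_{2g}$.
\end{thm}

\noindent
The summands of the homological motive of $X$ with coefficients in $\Lambda \subseteq \Q$ are given by the algebraic idempotents in $\Hr^{2g}(X \times X, \Lambda)$. The {\em reduced} motive is the summand given by $\Delta - \pi_0 - \pi_{2g}$.

\begin{corr} \label{C1}
For $g \geq 5$, the reduced homological motive of $X$ is indecomposable with coefficients in $\Z$, and even in $\Z_{(2)}$. Consequently, in any direct sum decomposition of the integral Chow motive of $X$, a single summand carries all of $\Hr^1(X), \ldots, \Hr^{2g-1}(X)$.
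\end{corr}

\begin{corr} \label{C2}
Let $p$ be odd and $g \geq 6p-3$. With coefficients in $\Z_{(p)}$, the reduced homological motive of $X$ is the direct sum of exactly $p-1$ indecomposable motives. They are given by the idempotents
\[ e_j = \sum_{\substack{0 < i < 2g \\ i \equiv j \bmod (p-1)}} \pi_i, \quad \quad j \in \Z/(p-1). \]
\end{corr}

\noindent
The method also applies to all powers of $X$ and all codimensions. The rank of the lattice of Hodge classes on $X^n$ tends to infinity with $g$. By contrast, we have:

\begin{thm} \label{T3}
Fix $p$ and $n \geq 1$. For all sufficiently large $g$, the algebra of algebraic classes in $\Hr^\ast(X^n, \F_p)$ is generated by the classes of divisors and of abelian subvarieties. Its total dimension is $(1+p)(1+p^2)\cdots(1+p^n)$.
\end{thm}

\begin{remark}
We do not claim that the bounds in theorem \ref{T2} are optimal. Corollary \ref{C1} is false for $g = 2,3$, and our argument does not decide the case $g=4$.
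\end{remark}

\section{The ideal of congruences} \label{ideal}

\medskip
\noindent
Fix a prime $p$ and an integer $n \geq 1$. For any principally polarized abelian variety $(Y,\theta)$, one has the following divisor classes on $Y^n$:
\[ \theta_i = \pr_i^\ast \theta, \quad \quad \ell_{ij} = (\pr_i - \pr_j)^\ast \theta - \theta_i - \theta_j \quad (i<j). \]
Let $N$ be the free abelian group on these symbols. For $d \in N$, we write $d_Y$, or just $d$, for the corresponding class on $Y^n$. We need three standard facts.

\begin{enumerate}[(i)]
\item The Hodge group of $X$ is $\Sp_{2g}$. By invariant theory, the algebra of rational Hodge classes on $X^n$ is generated by $N$ (see \cite{Mi}). Equivalently, it is spanned by the classes $\exp(d_X)$ for $d \in N$.

\item On an abelian variety, the Chern character takes values in integral cohomology, since this is so for a product of circles. The Todd class is trivial, so the Chern character commutes with push forward along homomorphisms. For a subvariety $Z$, the class $\ch(\mathcal{O}_Z)$ equals $[Z]$ plus terms of higher degree.

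\item If a polynomial in the $\theta_i$ and $\ell_{ij}$ lies in $\ch \K_0(X^n)$, then the same polynomial lies in $\ch \K_0(Y^n)$ for every principally polarized $Y$ of dimension $g$.
\end{enumerate}

\noindent
To see (iii), work over a connected fine moduli space with level structure. Every coherent sheaf on a fiber of the $n$-th power of the universal family occurs in one of countably many irreducible components of relative Quot schemes, each projective over the base. As $X$ is very general, a component that meets the fiber over $X$ maps onto the base. The Chern character is locally constant in a flat family, and (iii) follows.

\medskip
\noindent
Fix an elliptic curve $E$ with complex multiplication by the integers of an imaginary quadratic field in which $p$ splits. This choice only matters in claim \ref{isideal}. The group $\SL_2(\Z)$ acts on the real torus underlying $E$, and we define
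\[ L = L_n = \Hr^\ast(E^n,\Z)^{\SL_2(\Z)}. \]
This is an evenly graded subring and a direct summand. By the invariant theory used in (i), $L \otimes \Q$ is spanned by the classes $\exp(d_E)$. We say that a class of degree $2k$ has {\em weight} $k$. The part of $L$ of weight zero is $\Z$, and the part of weight one is $N$.

\medskip
\noindent
A symplectic basis identifies $X$ with $E^g$ as an oriented real torus, compatibly with the polarizations. Hence we get an isomorphism
\[ \Hr^\ast(X^n,\Z) = \Hr^\ast(E^n,\Z)^{\otimes g}, \quad \text{under which} \quad \exp(d_X) = \exp(d_E)^{\otimes g}. \]
By (i), every integral Hodge class lies in the direct summand $(L^{\otimes g})^{\Sigma_g}$ of symmetric tensors, and its image there does not depend on the basis. Symmetric tensors are dual to polynomials, by the perfect pairing
\[ (L^{\otimes g})^{\Sigma_g} \times \Sym^g(L^\vee) \longrightarrow \Z, \quad \quad \langle \xi, y_1 \cdots y_g \rangle = (y_1 \otimes \cdots \otimes y_g)(\xi). \]
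This pairing respects weights, and it satisfies $\langle \lambda^{\otimes g}, f \rangle = f(\lambda)$.

\medskip
\noindent
Let $x \in L^\vee$ be the coordinate of weight zero. List the basis of $N$ as $d_1, \ldots, d_m$, and let $y_1, \ldots, y_m$ be the dual coordinates of weight one. Pairing with $\exp(\sum c_i d_i)$ and comparing coefficients, we find for multi-indices $e, e'$ of total degree $k \leq g$ that
\begin{equation} \label{dual}
\langle d_1^{[e_1]} \cdots d_m^{[e_m]}, \; x^{g-k} y_1^{e'_1} \cdots y_m^{e'_m} \rangle = \begin{cases} 1 & \text{if } e = e', \\ 0 & \text{otherwise.} \end{cases}
\end{equation}
So for $k \leq g$ these divided monomials are a basis of the integral Hodge classes of weight $k$, and they remain independent mod $p$.

\begin{defn}
Let $P = \Sym(L^\vee) \otimes \F_p$, graded by polynomial degree. For $g \geq 1$, let $\mathcal{K}_g \subseteq (L^{\otimes g})^{\Sigma_g} \otimes \F_p$ be the space of Chern characters of elements of $\K_0(X^n)$, reduced mod $p$. Let $J_g \subseteq P_g$ be its annihilator, and set $J = \bigoplus_{g \geq 1} J_g$.
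\end{defn}

\noindent
By (iii), $J$ does not depend on the choice of the very general varieties $X$. By (i), it contains the reduction of every integral form that vanishes on all the classes $\exp(d_E)$.

\begin{claim} \label{isideal}
$J$ is an ideal of $P$.
\end{claim}
\begin{proof}
Let $y \in P_1$. We first find $\eta \in \K_0(E^n)$ such that $y(\lambda) = \int \lambda \cdot \ch(\eta)$ mod $p$ for all $\lambda \in L$.

Since $p$ splits, $\Hr^1(E,\Z_p)$ has a basis $a,b$ of eigenvectors for the complex multiplication, with $ab = \theta$, and some endomorphism of $E$ acts mod $p$ as the projector onto $a$. We have $\theta_i = a_ib_i$ and $\ell_{ij} = -(a_ib_j + a_jb_i)$. Applying that endomorphism in one factor, we see that each $a_ib_j$ is congruent to a divisor class. The corresponding line bundle has Chern character $1 + a_ib_j$ mod $p$, because $\exp(pd) \equiv 1$ for every class $d$ of degree two.

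It follows that the Chern characters mod $p$ include the span $B \subseteq \Hr^\ast(E^n,\F_p)$ of all monomials with equally many $a$'s and $b$'s. The intersection pairing is perfect on $B$, and $L \otimes \F_p$ is a subspace of $B$. Therefore $\eta$ exists.

Now let $f \in J_g$ and $\xi \in \mathcal{K}_{g+1}$. Take $X$ of dimension $g$. By (iii), $\xi$ is the reduction of a Chern character on $(X \times E)^n = X^n \times E^n$. By (ii), the push forward $\xi'$ of $\xi \cdot \ch(\eta)$ to $X^n$ lies in $\mathcal{K}_g$. It is obtained from $\xi$ by applying $y$ to the last tensor factor. Hence $\langle \xi, fy \rangle = \langle \xi', f \rangle = 0$.
\end{proof}

\noindent
Next we record the symmetries of $J$, which come from Mukai's derived equivalences \cite{Mu}. On $Y \times Y$, write $\ell = \ell_{12}$, and let $F$ be the correspondence $\exp(\ell)$. For $Y = E$, one computes that
\begin{equation} \label{fourier}
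F(1) = -\theta, \quad \quad F(\theta) = 1, \quad \quad F = \mathrm{id} \; \text{ on } \Hr^1(E).
\end{equation}
Let $F_i$ denote $F$ applied in the $i$-th factor of $Y^n$. It defines an automorphism of $L$.

\begin{claim} \label{symm}
The ideal $J$ is invariant under the automorphisms of $L$ given by the $F_i$, by multiplication with $\exp(d)$ for $d \in N$, and by $\GL_n(\Z)$. Moreover, suppose that $\phi : E^m \longrightarrow E^n$ is given by an integer matrix, and that $f$ lies in the ideal $J$ for $L_m$. Then $f \circ \phi^\ast$ lies in the ideal $J$ for $L_n$.
\end{claim}
\begin{proof}
Let $\sigma$ be any of these linear maps. Its analog for $X$ is $\sigma^{\otimes g}$. This analog is composed of pull backs, push forwards and products with Chern characters of line bundles, so it preserves Chern characters by (ii). Now use $\langle \xi, f \circ \sigma \rangle = \langle \sigma^{\otimes g} \xi, f \rangle$.
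\end{proof}

\section{The Frobenius congruences} \label{cong}

\medskip
\noindent
For linear forms $y, y'$ over $\F_p$, set
\[ D(y,y') = y^p y' - y \, y'^{\,p}. \]
This expression is $\F_p$-bilinear and alternating. All our congruences derive from the following one.

\begin{thm} \label{basic}
For every $n$, and every linear form $y$ of weight one, $x^{p-1}D(x,y)$ belongs to $J_{2p}$.
\end{thm}
\begin{proof}
Let $g = 2p$. If $m\,\theta^{[p]}$ is algebraic, then so is its product with $\theta^{p-1}$, namely
\[ m \, \frac{(2p-1)!}{p!} \, \theta^{[2p-1]}. \]
As $(2p-1)!/p!$ is prime to $p$, theorem \ref{ES} shows that $p$ divides $m$.

The $p$-th power sum is congruent mod $p$ to the $p$-th power of the first elementary symmetric function. Hence there is an integral polynomial $G$ such that, for every class $\alpha$ in $\K$-theory,
\begin{equation} \label{newton}
(p-1)! \, \big( \ch_p(\alpha) - c_1(\alpha)^{[p]} \big) = G(c_1(\alpha), \ldots, c_p(\alpha)).
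\end{equation}
Let $\alpha \in \K_0(X)$, and write $\ch(\alpha) = \sum m_k \theta^{[k]}$. The right side of \eqref{newton} is algebraic, so $p$ divides $m_p - m_1^p$. Thus
\begin{equation} \label{one}
m_p \equiv m_1 \mod p.
\end{equation}
By \eqref{dual}, this is the theorem for $n=1$.

The assertion is linear in $y$. By claim \ref{symm}, applied to the coordinate axes and planes of $X^n$, it remains to treat $n=2$ and $y=v$, where $u,v,w$ are the coordinates dual to $\theta_1, \ell, \theta_2$. Restriction to the two axes and to the antidiagonal proves the assertion for $u$, $w$ and $u+2v+w$. If $p$ is odd, we are done.

Let $p=2$, so that $g=4$. We must show that the coefficients of $\ell$ and $\ell^{[2]}$ in a Chern character on $X \times X$ have the same parity. Since $\ch_2 = c_1^{[2]} - c_2$, it suffices to show that $\ell^{[2]}$ has an even coefficient in every integral algebraic class of weight two. The coefficients of $\theta_1^{[2]}$ and $\theta_2^{[2]}$ in such a class are even, by restriction to the axes. If the coefficient of $\ell^{[2]}$ were odd, then after subtracting products of divisors we would find that $\ell^{[2]}$ itself is algebraic.

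Assume this, and choose $\alpha \in \K_0(X \times X)$ such that $\ch(\alpha)$ equals $\ell^{[2]}$ plus terms of higher weight. The Adams operation $\psi^2$ acts by $2^k$ in weight $k$, so $\ch(\psi^2\alpha)$ is divisible by $4$. From $2\lambda^2\alpha = \alpha^2 - \psi^2\alpha$, we obtain
\[ \ch(\alpha \cdot \lambda^2 \alpha) \equiv \tfrac{1}{2} \ch(\alpha)^3 = 45 \, \ell^{[6]} + (\text{terms of weight } 7 \text{ and } 8) \mod 2. \]
By \eqref{fourier}, $F_1F_2$ sends weight $k$ to weight $8-k$. It sends $\exp(t\ell)$ to $t^8\exp(-\ell/t)$, and hence $\ell^{[6]}$ to $\ell^{[2]}$. So $\mathcal{K}_4$ contains a class of the form
\[ \xi = \epsilon_0 + \epsilon_1 \theta_1 + \epsilon_2 \theta_2 + \epsilon_3 \ell + \ell^{[2]}, \quad \quad \epsilon_i \in \F_2. \]
Restricting to the axes and using \eqref{one}, we get $\epsilon_1 = \epsilon_2 = 0$. Finally, one has $\pr_{2\ast}\exp(\theta_1 + t\ell) = \exp(-t^2\theta)$, as may be checked on $E \times E$. Therefore $\pr_{2\ast}(\xi \cdot \exp(\theta_1)) = \epsilon_0 - \theta$ is the reduction of a Chern character on $X$. This contradicts \eqref{one}.
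\end{proof}

\noindent
For the rest of this section, let $n=2$. The lattice $L$ has basis $1, \theta_1, \ell, \theta_2, \theta_1\theta_2$, and we write $x,u,v,w,z$ for the dual coordinates. On $E \times E$, we have
\[ \exp(u\theta_1 + v\ell + w\theta_2) = 1 + u\theta_1 + v\ell + w\theta_2 + \delta \, \theta_1\theta_2, \quad \text{where} \quad \delta = uw - v^2. \]
So $J$ contains the irreducible quadric $xz - \delta$. Define the {\em affine form} of $f \in P_g$ to be the element $f(1,u,v,w,\delta)$ of $R = \F_p[u,v,w]$. It determines $f$ modulo the quadric. Hence membership in $J_g$ depends only on the affine form.

\medskip
\noindent
In these coordinates, the symmetries of claim \ref{symm} take the following shape:
\[ F_1(x,u,v,w,z) = (u,-x,v,z,-w), \quad \quad F_2(x,u,v,w,z) = (w,z,v,-x,-u). \]
Multiplication with $\exp(d)$ acts on affine forms by translating $(u,v,w)$. The group $\GL_2(\Z)$ fixes $x$, $z$ and $\delta$, and it transforms $(u,v,w)$ in the way that linear substitutions transform $(s^2,st,t^2)$. We shall use the swap $u \leftrightarrow w$ and the shear $(u,v,w) \mapsto (u+2v+w, v+w, w)$.

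\begin{defn}
Let $\ga \subseteq R$ be the homogeneous ideal obtained from $J \cap \F_p[x,u,v,w]$ by setting $x=0$. Equivalently, consider those elements of $J_g$ whose affine form has degree at most $g$. Then $\ga_g$ consists of the degree $g$ parts of these affine forms.
\end{defn}

\noindent
The ideal $\ga$ is invariant under $\GL_2(\Z)$. It is the part of $J$ that constrains correspondences:

\begin{claim} \label{kills}
If $\gamma \in \Hr^{2g}(X \times X,\F_p)$ is algebraic, then $\langle \gamma, \ga_g \rangle = 0$.
\end{claim}
\begin{proof}
By (ii), there is a class $\xi \in \mathcal{K}_g$ equal to $\gamma$ plus terms of weight greater than $g$. Let $f(x,u,v,w) \in J_g$. The terms of $f$ that involve $x$ have weight less than $g$, and the others have weight $g$. Hence $0 = \langle \xi, f \rangle = \langle \gamma, f(0,u,v,w) \rangle$.
\end{proof}

\begin{claim} \label{list}
The ideal $\ga$ contains the following forms.
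\begin{enumerate}[(a)]
\item For every $p$:
\[ u^{p-1}D(u,v), \quad \quad u^{2p-1}\delta, \quad \quad u^{2p-1}w - u^pw^p - u^{2p-2}\delta - \delta^p. \]
\item For $p=3$: $\; u^4w^2 - u^2w^4 + 2\delta(u^3w - uw^3)$.
\item For $p=2$: $\; \delta^2$, $\; u^3w + u^2w^2$ and $\; u^2\delta$.
\end{enumerate}
\end{claim}
\begin{proof}
Applying $F_1$ to theorem \ref{basic} gives
\begin{equation} \label{three}
u^{p-1}D(u,v), \quad u^{p-1}D(u,x), \quad u^{p-1}D(u,z) \; \in J_{2p}.
\end{equation}

(a) The first element of \eqref{three} lies in $\ga$ as it stands. The product of the second with $z$ lies in $J_{2p+1}$, and it has affine form $(u^{2p-1} - u^p)\delta$. The third has affine form $u^{2p-1}\delta - u^p\delta^p$. The translation $u \mapsto u+1$ sends $\delta$ to $\delta + w$, so it changes this affine form by
\[ (u+1)^{2p-1}(\delta + w) - u^{2p-1}\delta - \delta^p - u^pw^p - w^p. \]
This polynomial has degree $2p$, and its leading part is the last form in (a).

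(b) We have $u^2D(u,z) \in J_6$. Applying $F_2$ gives $z^2D(u,z) \in J_6$. Multiplication with $\exp(\theta_2)$ fixes $u$ and replaces $z$ by $z+u$, so $(z+u)^2D(u,z) \in J_6$. It follows that $uzD(u,z) \in J_6$. Its affine form is $f = u^4\delta^2 - u^2\delta^4$. For $c \in \F_3$, we have
\[ f(u+c,v,w) = (u^3+c)(u+c)(\delta+cw)^2 - (\delta^3+cw^3)(u+c)^2(\delta+cw). \]
Up to terms of degree at most four, the sum of these three translates is
\[ \delta^3(\delta + 2uw) - (u^4w^2 - u^2w^4) - 2\delta(u^3w - uw^3). \]
Now subtract the image of this sum under the swap. The part of degree eight cancels, and the part of degree six is $-2$ times the form in (b).

(c) In characteristic two, one has the identity
\[ (u+w)D(u+w,y) + uD(u,y) + wD(w,y) = yD(u,w). \]
Take $y=x$. By \eqref{three}, the swap and the shear, the three terms on the left lie in $J$. So $xD(u,w) \in J$.

Next take $y=v$. The shear applied to $uD(u,v)$ shows that $(u+w)D(u+w,v+w) \in J$, and the identity then gives $(u+v+w)D(u,w) \in J$. Applying $F_1$, we get $(x+v+z)D(x,z) \in J_4$. The affine form of this element is
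\[ \delta + \delta^3 + v(\delta+\delta^2). \]
Sum it over the four translations of $(u,w)$ by $\F_2^2$. The sums of $\delta$ and of $\delta^2$ both equal $1$, and the sum of $\delta^3$ is $(u^2+u+1)(w^2+w+1) + v^2 + v^4$. The total is
\[ (\delta + \delta^2) + (u^2w + uw^2) + (u+u^2) + (w+w^2). \]
This is the affine form of $xD(x,z) + xD(u,w) + xD(x,u) + xD(x,w)$. The last three summands lie in $J_4$, and hence so does $xD(x,z)$. Its affine form is $\delta+\delta^2$, so $\delta^2 \in \ga$. Its image under $F_1$ is $uD(u,w) = u^3w + u^2w^2$, which therefore lies in $\ga$. The last form in (a) now gives $u^2\delta \in \ga$.
\end{proof}

\section{Algebraic cycles mod $p$} \label{proofs}

\medskip
\noindent
For coprime integers $s,t$, let $B_{s,t}$ be the class of the kernel of $s\pr_1 - t\pr_2 : X \times X \longrightarrow X$. It is the pull back of the class $\theta^{[g]}$ of a point, and $B_{1,1} = \Delta$. Sorting the terms by bidegree gives
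\begin{equation} \label{kunneth}
B_{s,t} = (s^2\theta_1 + st\,\ell + t^2\theta_2)^{[g]} = \sum_{i=0}^{2g} s^{2g-i}t^i \, \pi_i.
\end{equation}
In particular, $B_{1,r} = [r]^\ast$ and $B_{0,1} = \pi_{2g}$. For $f \in R_g$, equation \eqref{dual} shows that $\langle B_{s,t}, f \rangle = f(s^2,st,t^2)$, and that $\langle \pi_i, f \rangle$ is the coefficient of $s^{2g-i}t^i$ in this binary form.

\medskip
\noindent
The substitution $f \mapsto f(s^2,st,t^2)$ identifies $(R/\delta)_g$ with the space of binary forms of degree $2g$. Let $W_g$ be the image of $\ga_g$. It is invariant under $\GL_2(\Z)$, and the product of $W_g$ with any quadratic form lies in $W_{g+1}$.

\bigskip
\noindent
{\bf The proof of theorem \ref{T1}}

\medskip
\noindent
Say that an index $i$ {\em occurs} in $W_g$ if some element of $W_g$ has a nonzero coefficient at $s^{2g-i}t^i$. By claim \ref{kills}, the projector $\pi_i$ is then not algebraic mod $p$. If $i$ occurs in $W_g$, then so does $2g-i$, and $i$, $i+1$, $i+2$ all occur in $W_{g+1}$. It is therefore enough to show that $1, \ldots, 4p-1$ occur in $W_{2p}$.

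\medskip
\noindent
By claim \ref{list}(a), the space $W_{2p}$ contains
\[ s^{3p-1}D(s,t) = s^{4p-1}t - s^{3p}t^p \quad \text{and} \quad s^{4p-2}t^2 - s^{2p}t^{2p}. \]
So $p$, $2p$ and $3p$ occur. Replacing $s$ by $s+t$ in the first form, we obtain
\[ (s+t)^{3p-1}D(s,t) = (s^p+t^p)^3 \sum_{r=1}^{p-1} (-1)^{r-1} s^{p-r}t^r. \]
For $0 \leq j \leq 3$ and $0<r<p$, the coefficient of index $jp+r$ is $\pm\binom{3}{j}$. This finishes the proof unless $p=3$, in which case the indices $4,5,7,8$ remain. By claim \ref{list}(b), $W_6$ contains $s^8t^4 - s^4t^8$, so $4$ and $8$ occur. After replacing $s$ by $s+t$, the coefficient of index $5$ becomes $8$, which is nonzero mod $3$. So $5$ and $7$ occur as well. \qed

\bigskip
\noindent
{\bf The proof of theorem \ref{T2}}

\medskip
\noindent
The $p+1$ classes in the statement are algebraic. They are independent, since they evaluate binary forms of degree $2g \geq p$ at the distinct points of $\mathbb{P}^1(\F_p)$. By \eqref{dual} and claim \ref{kills}, the space of algebraic classes embeds in the dual of $R_g/\ga_g$. So we need only show that this quotient has dimension at most $p+1$.

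\medskip
\noindent
Let $p$ be odd. By claim \ref{list}(a) and symmetry, $\ga$ contains $y^{2p-1}\delta$ for $y = u$, $w$ and $u+2v+w$. These three linear forms are a basis of $R_1$, so their $(2p-1)$-st powers generate $R$ in all degrees greater than $3(2p-2)$. As $g-2 \geq 6p-5$, we conclude that $\delta R_{g-2} \subseteq \ga_g$. Thus $R_g/\ga_g$ is the quotient of the binary forms of degree $2g$ by $W_g$.

\medskip
\noindent
Now $W_g$ contains all multiples of $s^{3p-1}D(s,t)$ and of $t^{3p-1}D(s,t)$ of degree $2g$. Since $2g-p-1 \geq 6p-3$, it contains all multiples of $D(s,t)$ of that degree. These have codimension $p+1$, as required.

\medskip
\noindent
Let $p=2$, and assume for now only that $g \geq 5$. Call two monomials of the same degree equivalent if their sum lies in $\ga$. By claim \ref{list} and the swap, the following monomials are all equivalent:
\[ u^3v, \quad u^2v^2, \quad u^3w, \quad u^2w^2, \quad v^4, \quad uw^3, \quad v^2w^2, \quad vw^3. \]
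It follows that $uv^4 \sim u \cdot u^2v^2 = v \cdot u^3v \sim v^5$, and likewise $wv^4 \sim v^5$. Hence every monomial of degree $g$ that is divisible by a member of the list is equivalent to $v^g$.

\medskip
\noindent
Suppose that a monomial $u^iv^jw^k$ of degree $g$ is divisible by no member of the list. Then $j \leq 3$. If $i \geq 3$, then $j=k=0$. If $i=2$, then $j,k \leq 1$, which is impossible for $g \geq 5$. The same holds with $i$ and $k$ exchanged. So the only such monomials are $u^g$, $w^g$ and, when $g=5$, the monomial $uv^3w$. For $g \geq 6$, the quotient $R_g/\ga_g$ is therefore spanned by $u^g$, $v^g$ and $w^g$. \qed

\bigskip
\noindent
{\bf The proof of corollary \ref{C1}}

\medskip
\noindent
Let $\gamma \in \Hr^{2g}(X \times X,\F_2)$ be algebraic, and set $c = \langle \gamma, v^g \rangle$. The diagonal pairs to $1$ with every monomial in $R_g$. By the preceding proof, $\gamma - c\Delta$ pairs to zero with all monomials except possibly $u^g$, $w^g$ and $uv^3w$. By \eqref{dual}, it is a linear combination of $\pi_0$, $\pi_{2g}$ and, when $g=5$, the class $\nu = \theta_1\ell^{[3]}\theta_2$.

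\medskip
\noindent
As an operator, $\nu$ begins and ends with multiplication by $\theta$. Since $\theta^2 = 2\theta^{[2]}$, we have $\nu \circ \nu = 0$ mod $2$. Hence $\gamma \circ \gamma$ acts on $\bigoplus_{0<i<2g} \Hr^i(X,\F_2)$ as the scalar $c$.

\medskip
\noindent
It follows that an algebraic idempotent with coefficients in $\Z_{(2)}$ acts on $\bigoplus_{0<i<2g} \Hr^i(X,\Z_{(2)})$ by an idempotent that is congruent mod $2$ to zero or to the identity. Such an idempotent is equal to zero or to the identity. \qed

\bigskip
\noindent
{\bf The proof of corollary \ref{C2}}

\medskip
\noindent
The splitting is constructed from eigenvalues, as in Adams' splitting of $p$-local $\K$-theory \cite{A}. Let $A \subseteq \Hr^{2g}(X \times X,\Z_{(p)})$ be the ring of algebraic classes, and let $r$ be a primitive root mod $p$. As $k$ grows, the elements $[r^{p^k}]^\ast$ converge in $A \otimes \Z_p$. Their limit acts on $\Hr^i$ by $\zeta^i$, where $\zeta$ is a primitive $(p-1)$-st root of unity. The projectors onto its eigenspaces lie in $A \otimes \Z_p$, and hence so do the $e_j$. Since the $e_j$ are integral classes, and $\Z_p$ is faithfully flat over $\Z_{(p)}$, they lie in $A$.

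\medskip
\noindent
By theorem \ref{T2}, every element of $A$ acts on the image of $e_j$ as a scalar mod $p$. So an idempotent in $A$ acts there as zero or as the identity. \qed

\bigskip
\noindent
{\bf The proof of theorem \ref{T3}}

\medskip
\noindent
Let $\LG$ be the Grassmannian of Lagrangian subspaces of $\Z^n \oplus (\Z^n)^\vee$, regarded as a scheme over $\Z$. Over a field, a Lagrangian amounts to a subspace $U$ of the first summand (its projection), together with a symmetric bilinear form on $U$. So the number of points of $\LG$ over $\F_p$ is
\[ M = \sum_{U \subseteq \F_p^n} p^{\binom{\dim U + 1}{2}} = \prod_{i=1}^n (1+p^i). \]
We first show that the algebraic classes span a space of dimension at most $M$, and then exhibit $M$ independent ones.

\medskip
\noindent
Choose a basis $a,b$ of $\Hr^1(E,\Z)$ with $ab = \theta$. The elements of $N$ are the classes $\sum S_{ij}a_ib_j$, where $S$ is a symmetric integer matrix. Up to fixed signs, the coefficients of $\exp(\sum S_{ij}a_ib_j)$ are the minors of $S$, which are the Pl\"ucker coordinates of the graph of $S$. In this way $L$ becomes a direct summand of $\bigwedge^n \Z^{2n}$, and the equations of $\LG$ vanish on all the classes $\exp(d_E)$. Their restrictions to $L$ therefore reduce to elements of $J$. So $Z = \Proj(P/J)$ is a closed subscheme of $\LG \otimes \F_p$.

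\medskip
\noindent
The open set $x \neq 0$ in $\LG$ is the affine space of symmetric matrices. By theorem \ref{basic}, the equations $S_{ij}^p = S_{ij}$ hold on the part of $Z$ in this open set. That part is therefore reduced, and consists of $\F_p$-rational points.

\medskip
\noindent
For $I \subseteq \{1, \ldots, n\}$, let $x_I$ be the coefficient of $\prod_{i \in I} a_ib_i$. By \eqref{fourier}, we have $x_I = x \circ \prod_{i \in I} F_i$. So by claim \ref{symm}, the part of $Z$ where $x_I \neq 0$ is also reduced and consists of rational points. The conditions $x_I \neq 0$ express transversality to the $2^n$ coordinate Lagrangians. They cover $\LG$: a Lagrangian with projection $U$ is transverse to $C \oplus C^\perp$, for any coordinate subspace $C$ complementary to $U$. We conclude that $Z$ has length at most $M$. Hence, for large $g$,
\[ \dim \mathcal{K}_g = \dim (P/J)_g \leq M. \]
By (ii), every nonzero homogeneous algebraic class is the leading term of an element of $\mathcal{K}_g$. So the total dimension of the algebraic classes is at most $M$.

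\medskip
\noindent
Now let $U \subseteq \F_p^n$ have dimension $r$. Lift it to a direct summand of $\Z^n$, and let $\iota_U : X^r \longrightarrow X^n$ be the resulting inclusion of a direct factor. Let $A_U \subseteq \Hr^\ast(X^n,\F_p)$ be the span of the classes $\iota_{U\ast}(\mu)$, where $\mu$ runs over the monomials in the $\theta_i$ and $\ell_{ij}$ on $X^r$ with all exponents less than $p$. These divisor classes extend to $X^n$. So each $\iota_{U\ast}(\mu)$ is the product of the class of an abelian subvariety with divisors.

\medskip
\noindent
The monomials $\mu$ have degree at most $k = (p-1)\binom{n+1}{2}$, and mod $p$ they are unit multiples of divided monomials. By \eqref{dual}, they are independent for $g \geq k$. As $\iota_{U\ast}$ is injective, $A_U$ has dimension $p^{\binom{r+1}{2}}$. It remains to show that the sum of the spaces $A_U$ is direct.

\medskip
\noindent
Let $\lambda_U \in L \otimes \F_p$ be the class of the corresponding subvariety $E^r \subseteq E^n$. It is the product of a basis of $U^\perp \otimes \Hr^1(E,\F_p)$. So the $\lambda_U$ define distinct points of $\Proj P$, with homogeneous ideals $\gm_U$. Each class $\iota_{U\ast}(\mu)$ is a sum of pure tensors in which at most $k$ of the $g$ factors differ from $\lambda_U$. It therefore pairs to zero with the degree $g$ part of $\gm_U^{k+1}$. Since the points are distinct, the map
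\[ P_g \longrightarrow \bigoplus_U \, (P/\gm_U^{k+1})_g \]
is surjective for large $g$. Its dual is then injective, so the sum of the $A_U$ is direct. This sum has dimension $M$, and hence it is the whole algebra of algebraic classes. \qed

\begin{thebibliography}{EGFS}

\bibitem[A]{A} J. F. Adams, {\em Lectures on generalised cohomology}, in: Category Theory, Homology Theory and their Applications III, Lecture Notes in Math. 99, Springer, 1969.

\bibitem[BG]{BG} T. Beckmann and O. de Gaay Fortman, {\em Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties}, Compos. Math. 159 (2023).

\bibitem[BL]{BL} C. Birkenhake and H. Lange, {\em Complex Abelian Varieties}, second edition, Springer, 2004.

\bibitem[DM]{DM} C. Deninger and J. Murre, {\em Motivic decomposition of abelian schemes and the Fourier transform}, J. Reine Angew. Math. 422 (1991), 201--219.

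\bibitem[EGFS]{EGFS} P. Engel, O. de Gaay Fortman and S. Schreieder, {\em Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[ES]{ES} P. Engel and S. Schreieder, {\em On the degree of subvarieties on abelian varieties}, arXiv:2606.31894.

\bibitem[H]{H} J. Hasan, H. Hassan, M. Lin, M. Manivel, L. McBeath and B. Moonen, {\em Integral aspects of Fourier duality for abelian varieties}, arXiv:2407.06184.

\bibitem[Ka]{Ka} B. Kahn, {\em Divided powers on abelian varieties}, arXiv:2602.11135.

\bibitem[Kl]{Kl} S. Kleiman, {\em Algebraic cycles and the Weil conjectures}, in: Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968, 359--386.

\bibitem[Mi]{Mi} J. S. Milne, {\em Lefschetz classes on abelian varieties}, Duke Math. J. 96 (1999), 639--675.

\bibitem[Mu]{Mu} S. Mukai, {\em Duality between $D(X)$ and $D(\hat{X})$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981), 153--175.

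\bibitem[RS]{RS} I. Rosas-Soto, {\em Chow K\"unneth decomposition for \'etale motives}, arXiv:2403.00159.

\bibitem[S]{S} J. Suh, {\em Standard conjecture of K\"unneth type with torsion coefficients}, Algebra Number Theory 11 (2017), no. 7, doi:10.2140/ant.2017.11.1573.

\end{thebibliography}

\end{document}
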